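\documentclass{amsart}
\usepackage{a4wide,amssymb}

\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Examples}[Lemma]{Examples}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathbf T}
\newcommand{\kk}{\mathbf k}
\newcommand{\kt}{\tilde{\mathbf k}}
\newcommand{\kb}{\bar{\mathbf k}}
\newcommand{\ox}{\otimes}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Secondary lifts and complex cobordism]
{Secondary lifts\\ and the derived category of complex cobordism}
\author{Claude}
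\date{Autonomous unpublished manuscript}

\maketitle

We prove that the derived category of $MU$, that is, the homotopy category of
$MU$-module spectra, is not an algebraic triangulated category. The same holds
for $BP$ at every prime $p$. Schwede \cite{Sc} showed by means of the $p$-order
that the $p$-local stable homotopy category is not algebraic. This invariant
cannot decide the question for $MU$: it is infinite there, as in the algebraic
case, because $MU/p$ is an associative $MU$-algebra \cite{An}; compare \cite{Be}.
Moreover, some close relatives of $MU$ do have algebraic derived categories.
Extending work of Bousfield, Franke and Patchkoria \cite{Pa}, Patchkoria and
Pstr\k{a}gowski \cite{PP} proved that for $R=BP\langle h\rangle$ or $E(h)$ the
derived categories of $R$ and of $\pi_*R$ are equivalent if $\pi_*R$ has global
dimension $d\le 2p-3$, and that the equivalence is triangulated if $d\le 2p-5$.
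Our main result \ref{main} shows that for $d\ge 2p+15$ there is no algebraic model
of any kind. So their bound is optimal up to an additive constant. As a second
application we answer in the negative the lifting problem for finite group
actions on the $K$-theory of Kirchberg algebras \cite{BKP,Ka}, see
\ref{kirchberg}.

The method shares its secondary viewpoint with Baues and Jibladze \cite{BJ}. They show that the first
differential of an Adams type spectral sequence depends only on the track
extension of a small subcategory which carries the resolutions. This extension
can then be replaced by any equivalent one that is easier to handle. We make a similar
restriction in studying the realizability of modules. Our subcategory consists of free
modules and of those maps between them which are polynomials in the $p^e$-th
powers of finitely many elements. In any algebraic category the higher structure
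on this subcategory becomes trivial modulo $p^N$ when $e$ is large. For $BP$ its
secondary structure has an explicit model which does not depend on $e$, and this
model has a nonzero secondary differential.

Throughout, $p$ is a prime and $q=2p-2$. Ring spectra and maps between them are
$E_1$ unless stated otherwise. Diagrams of module spectra are functors of
$\infty$-categories, and ordinary rings and modules are identified with their
Eilenberg--Mac Lane spectra.

\section{Realizable modules}\label{real}

We begin with the invariant that will distinguish the two kinds of categories,
and with the modules on which it will be evaluated.

\begin{Definition}
Let $G$ be an object of a triangulated category $\T$, with graded endomorphism
ring $\Gamma=[G,G]_*$. We order the multiplication so that $[G,X]_*$ is a left
$\Gamma$-module. A graded $\Gamma$-module is \emph{realizable} if it is
isomorphic to $[G,X]_*$ for some object $X$ of $\T$.

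The category $\T$ is \emph{algebraic} if it is triangle equivalent to the stable
category of a Frobenius exact category. We call $\T$ \emph{weakly algebraic} if
there is an equivalence of categories from $\T$ to an algebraic triangulated
category which commutes with suspension up to natural isomorphism. Such an
equivalence need not preserve exact triangles, but it preserves realizability.
\end{Definition}

\begin{Example}\label{spectral}
Let $\T$ be the homotopy category of a stable $\infty$-category and let $R$ be
the endomorphism ring spectrum of $G$. Then every realizable module is the
homotopy of an $R$-module, namely of the mapping spectrum from $G$ to $X$.
\end{Example}

\begin{Definition}\label{twist}
A \emph{parameter sequence} in a graded commutative ring $\Gamma$ is a sequence
$x=(x_1,\dots,x_n)$ of homogeneous elements of even degree such that
$p,x_1,\dots,x_n$ is a regular sequence.

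Give $\Z^n$ the product order. A \emph{finite diagram} is a functor $M$ from
$\Z^n$ to abelian groups such that $\bigoplus_aM(a)$ is a finite $p$-group. We
denote this sum again by $M$. It is a $\Z^n$-graded module over
$\Z[y]=\Z[y_1,\dots,y_n]$, where $y_i$ acts by the structure maps in the $i$-th
direction. For $e\ge0$ the \emph{Frobenius twist} of $M$ is the graded
$\Gamma$-module
$$
M^{(e)}=\Gamma\ox_{\Z[y]}M,\qquad y_i\mapsto x_i^{p^e}.
$$
Here $M(a)$ is placed in degree $|a|=p^e\sum_ia_i|x_i|$.
\end{Definition}

\begin{Lemma}\label{flat}
Let $x$ be a parameter sequence, $M$ a finite diagram and $e\ge0$.
\begin{itemize}
\item[a)] One has $\Tor_i^{\Z[y]}(\Gamma,M)=0$ for $i>0$, and $M^{(e)}$ has a
finite resolution by finitely generated free graded $\Gamma$-modules.
\item[b)] If $v\in\Gamma$ is not in the ideal $(p,x_1,\dots,x_n)$, then there is
a $\Z[y]$-linear map $r:M^{(e)}\to M$ with $r(v\ox m)=m$ for all $m\in M$.
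\end{itemize}
\end{Lemma}

\begin{proof}
The sequence $p,x_1^{p^e},\dots,x_n^{p^e}$ is regular. Hence the Koszul
resolution of $\F_p=\Z[y]/(p,y)$ remains a resolution after tensoring with
$\Gamma$. Since $M$ has a finite filtration with quotients $\F_p$, this proves
a).

For b) we may assume $M\ne0$. The quotient $U$ of $\Z[y]$ by the annihilator of
$M$ is a finite local ring with residue field $\F_p$. As in a), the higher Tor
groups of $\Gamma$ and $U$ vanish. So for $\Gamma_U=\Gamma\ox_{\Z[y]}U$ we get
$$
\Tor_1^U(\Gamma_U,\F_p)=\Tor_1^{\Z[y]}(\Gamma,\F_p)=0 .
$$
The maximal ideal of $U$ is nilpotent. Therefore any lift of a basis of
$\Gamma_U\ox_U\F_p$ is a $U$-basis of $\Gamma_U$, and we can choose such a basis
containing $v$. Tensoring the $v$-coordinate $\Gamma_U\to U$ with $M$ gives $r$.
\end{proof}

\section{Frobenius twists in algebraic categories}\label{alg}

In this section we show that in an algebraic category every finite diagram has a
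realizable Frobenius twist. The reason is that modulo $p^N$ high $p$-th powers
commute coherently. The same phenomenon, without the coherence, underlies the
centrality of powers of $v_h$-self maps in \cite{HS}.

\begin{Lemma}\label{frobenius}
Let $A$ be a differential graded algebra over $\Lambda=\Z/p^N$, and let
$x_1,\dots,x_n$ be central elements of even degree in $H_*A$. Then for some
$e\ge0$ there are maps of differential graded $\Lambda$-algebras
$$
\Lambda[y]\xleftarrow{\ \sim\ }P'\longrightarrow A,
$$
of which the first is a quasi-isomorphism, inducing $y_i\mapsto x_i^{p^e}$ in
homology.
\end{Lemma}

\begin{proof}
Let $P=\Lambda[y]$, with zero differential and augmentation ideal $\bar P$. We
take for $P'$ the cobar construction on the bar construction of $P$. A map
$P'\to A$ is an $A_\infty$-morphism. This is a sequence of maps
$f_r:\bar P^{\ox r}\to A$ of degree $r-1$, for $r\ge1$, with
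$$
\partial f_r=\sum_i\pm f_{r-1}(1^{\ox i}\ox\mu\ox1^{\ox r-i-2})
+\sum_{i+j=r}\pm f_i\cdot f_j ,
\leqno{(*_r)}
$$
where $\mu$ is the product of $P$. Since $\bar P$ is $\Lambda$-free, we can choose
$f_1$ and $f_2$ satisfying $(*_1)$ and $(*_2)$ and inducing $y_i\mapsto x_i$.

Suppose that $f_1,\dots,f_m$ satisfy $(*_1),\dots,(*_m)$, where $m\ge2$. We use
the usual obstruction theory for $A_\infty$-morphisms. The right side of
$(*_{m+1})$ takes values in the cycles of $A$ and defines a Hochschild cocycle,
with class
$$
o\in HH^{m+1}(P;H_*A).
$$
Adding to $f_m$ a cochain with values in cycles changes this cocycle by the
corresponding coboundary. So if $o=0$, then $f_{m+1}$ exists after such a change
of $f_m$.

The bimodule $H_*A$ is symmetric. Hence the Hochschild cochain complex is
obtained by applying $\Hom_P(-,H_*A)$ to the Hochschild chain complex of $P$. The
latter consists of free $P$-modules and has the free homology modules
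$\Omega^r_{P/\Lambda}$. This gives a natural isomorphism
$$
HH^r(P;H_*A)\cong\Hom_P(\Omega^r_{P/\Lambda},H_*A).
$$
Let $\varphi:P\to P$ be the $\Lambda$-algebra map $y_i\mapsto y_i^{p^N}$, with the
grading of the source adjusted accordingly. It induces zero on
$\Omega^r_{P/\Lambda}$ for $r>0$. The maps $f_r\varphi^{\ox r}$ again satisfy
$(*_1),\dots,(*_m)$, and their obstruction is $\varphi^*o=0$. Thus we can pass
from $m$ to $m+1$ at the cost of replacing $e$ by $e+N$. For $m\ge n$ the
obstruction group is zero, so no further change of $e$ is needed. From then on
each $f_m$ is modified at most once, and we obtain an $A_\infty$-morphism.
\end{proof}

\begin{Theorem}\label{algebraic}
Let $\T$ be weakly algebraic and idempotent complete. Let $G$ be an object such
that $\Gamma=[G,G]_*$ is graded commutative, and let $x$ be a parameter sequence
in $\Gamma$. Then for every finite diagram $M$ there is $e\ge0$ such that
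$M^{(e)}$ is realizable.
\end{Theorem}

\begin{proof}
We may assume that $\T$ is algebraic. By a theorem of Keller \cite[4.3]{Ke}, see
also \cite[7.5]{Kr}, there is a differential graded ring $A$ and a triangle
equivalence from the thick subcategory generated by $G$ to the category of perfect
$A$-modules which sends $G$ to $A$. In particular $H_*A=\Gamma$. We may take $A$
to be flat over $\Z$.

Choose $N$ with $p^NM=0$ and put $\Lambda=\Z/p^N$. Since $p$ is not a zero divisor
in $\Gamma$, the homology of $A\ox\Lambda$ is $\Gamma/p^N$. Apply \ref{frobenius}
to $A\ox\Lambda$ and form the $A$-module
$$
X=(A\ox\Lambda)\ox^{\mathrm L}_{P'}M .
$$
Its K\"unneth spectral sequence begins with
$\Tor^{\Lambda[y]}(\Gamma/p^N,M)=\Tor^{\Z[y]}(\Gamma,M)$. So $H_*X\cong M^{(e)}$ by
\ref{flat}\,a). Finally, a module whose homology has a finite resolution by
finitely generated free modules is perfect, by induction on the length of the
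resolution. Hence $X$ corresponds to an object of $\T$.
\end{proof}

\section{Secondary lifts}\label{lifts}

We now turn to ring spectra with homotopy in degrees divisible by $q$. For these,
the first structure beyond the homotopy category of free modules consists of
$q$-fold homotopies, which take the place of the tracks in \cite{BJ}. We describe
a model for the part of this structure that involves $v_1$.

Let $\kk=\Z_{(p)}$, let $\alpha$ generate $\pi_{q-1}\Sph_{(p)}=\Z/p$, and let
$C\alpha$ be its cone. The map $\pi_q\Sph_{(p)}\to\pi_qC\alpha$ is zero. Indeed
its source vanishes for odd $p$ and is generated by $\alpha^2$ for $p=2$. Thus
$\pi_iC\alpha=0$ for $0<i<q$, and $\pi_qC\alpha$ is the free $\kk$-module on a
class $v$ of degree $p$ on the top cell.

Let $B$ be the free $p$-local ring spectrum with a nullhomotopy of $\alpha$. It
has cells in dimensions $0,q,2q,\dots$, so $C\alpha\to B$ is an isomorphism on
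$\pi_i$ for $i\le q$. We put
$$
\kt=\tau_{\le q}B,\qquad \pi_*\kt=\kk[v]/(v^2).
$$
A ring spectrum $R$ with $\pi_{q-1}R=0$ admits a map $B\to R_{(p)}$. The image of
$v$ is well defined in $\pi_qR/p$ and is denoted by $v_1$. If $R$ is complex
oriented, this is the usual class $v_1$ up to a unit of $\F_p$.

\begin{Definition}
Let $J$ be a small $\infty$-category, for instance a poset or a space, and let $L$
be a $J$-diagram of bounded below $\kk$-module spectra. A \emph{secondary lift} of
$L$ is a $J$-diagram $\tilde L$ of bounded below $\kt$-modules together with an
equivalence $\kk\ox_{\kt}\tilde L\simeq L$.
\end{Definition}

We call the functor $\kk\ox_{\kt}-$ \emph{reduction}. It commutes with colimits
and with restriction of diagrams. It preserves the lowest nonzero homotopy group,
and therefore detects equivalences between bounded below modules.

The next lemma is a form of the standard obstruction theory for square-zero
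extensions. Compare the realizability obstructions in \cite{BKS,Sa}.

\begin{Lemma}\label{kappa}
There are morphisms $\kappa_L:L\to\Sigma^{q+2}L$, natural in the $J$-diagram $L$,
with the following properties.
\begin{itemize}
\item[a)] If $L$ has a secondary lift, then $\kappa_L=0$.
\item[b)] If $\kappa_L=0$ and all values of $L$ are free $\kk$-modules in degree
$0$, then $L$ has a secondary lift.
\end{itemize}
\end{Lemma}

\begin{proof}
Reduce the cofiber sequence
$\kt\to\kk\xrightarrow{\partial}\Sigma^{q+1}\kk$. One finds that the homotopy of
$\kk\ox_{\kt}\kk$ consists of one copy of $\kk$ in each degree $i(q+1)$, $i\ge0$.
One also finds that the adjoint $\kk\ox_{\kt}\kk\to\Sigma^{q+1}\kk$ of $\partial$
is an isomorphism on $\pi_{q+1}$. For the $\kk$-bimodule
$T=\tau_{\le q+1}(\kk\ox_{\kt}\kk)$ we therefore have a natural cofiber sequence
$$
\Sigma^{q+1}L\to T\ox_\kk L\to L\xrightarrow{\kappa_L}\Sigma^{q+2}L,
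$$
which defines $\kappa_L$.

If $\tilde L$ is a secondary lift, then the reduction of the unit $\tilde L\to L$
is a $\kk$-linear section of $\kk\ox_{\kt}L\to L$. This map factors through
$T\ox_\kk L$, which proves a).

If $\kappa_L=0$, choose a $\kk$-linear retraction $T\ox_\kk L\to\Sigma^{q+1}L$. Its
composite with $\kk\ox_{\kt}L\to T\ox_\kk L$ is adjoint to a $\kt$-linear map
$\delta:L\to\Sigma^{q+1}L$. Let $\tilde L$ be the fiber of $\delta$. For an object
$a$ of $J$, the $\kk$-module $\kk\ox_{\kt}L(a)$ is a sum of shifted free modules.
So the adjoint of $\delta(a)$ is determined by its effect on $\pi_{q+1}$, where it
is an isomorphism. Hence, up to an automorphism of the target, $\delta(a)$ is a
sum of copies of $\partial$. It follows that $\kk\ox_{\kt}\tilde L\to L$ is an
equivalence at every $a$.
\end{proof}

\begin{Lemma}\label{extract}
Let $X$ be a $J$-diagram of $B$-modules with $\pi_iX=0$ for $0<i<q$, and let $M$ be
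a $J$-diagram of ordinary $\kk$-modules. Suppose that there are natural maps
$\iota:M\to\pi_0X$ and $\rho:\pi_qX\to M$ with $\rho(v\cdot\iota m)=m$. Then $M$ has
a secondary lift.
\end{Lemma}

\begin{proof}
The diagram $\tau_{\le q}\tau_{\ge0}X\simeq\tau_{\le q}(\kt\ox_B\tau_{\ge0}X)$ is a
diagram of $\kt$-modules, and it is an extension of $\pi_0X$ by $\Sigma^q\pi_qX$.
Pull this extension back along $\iota$ and push it out along $\rho$. The resulting
diagram $\tilde M$ has $\pi_*\tilde M=\pi_*\kt\ox_\kk M$ as a $\pi_*\kt$-module. The
K\"unneth spectral sequence now shows that $\kk\ox_{\kt}\tilde M\to M$ is an
equivalence.
\end{proof}

\begin{Definition}\label{admissible}
Let $R$ be a ring spectrum such that $\pi_*R$ is commutative and concentrated in
degrees divisible by $q$. A parameter sequence $x$ in $\pi_*R$ is
\emph{admissible} if
\begin{itemize}
\item there are an $E_2$-ring spectrum $R_0$ with $\pi_{q-1}R_0=0$ and a map of ring
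spectra $R_0\to R$ whose image in homotopy contains all $x_i$;
\item the class $v_1$ is nonzero in $\pi_*R/(p,x_1,\dots,x_n)$.
\end{itemize}
\end{Definition}

\begin{Proposition}\label{topological}
Let $x$ be an admissible sequence for $R$ and let $M$ be a finite diagram. If for
some $e\ge0$ there is an $R$-module $X$ with $\pi_*X\cong M^{(e)}$, then $M$ has a
secondary lift.
\end{Proposition}

\begin{proof}
The spectrum $X$ is $p$-local, so we may localize $R_0$ and $R$ at $p$. Let
$\Sph[y_i]$ be the free ring spectrum on a generator of degree $p^e|x_i|$. Choose
maps of ring spectra $B\to R_0$ and $\Sph[y_i]\to R_0$, the latter sending $y_i$ to
a preimage of $x_i^{p^e}$. Since $R_0$ is $E_2$, its multiplication is a map of
ring spectra. So we obtain maps of ring spectra
$$
B\ox\Sph[y_1]\ox\dots\ox\Sph[y_n]\to R_0\to R .
$$
A module $Y$ over $\Sph[y_i]$, in any presentable stable $\infty$-category,
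determines functorially the $\Z$-diagram $j\mapsto\Sigma^{-j|y_i|}Y$ with structure
maps $y_i$. Applying this once for each variable gives a $\Z^n$-diagram of
$B$-modules $a\mapsto\Sigma^{-|a|}X$. Its homotopy is concentrated in degrees
divisible by $q$.

Define $\iota:M(a)\to\pi_{|a|}X$ by $\iota m=1\ox m$. Let $r$ be given by
\ref{flat}\,b) for the image of $v$ in $\pi_qR$, and define $\rho$ as the composite
$$
\pi_{|a|+q}X\subset M^{(e)}\xrightarrow{\ r\ }M\longrightarrow M(a),
$$
where the last map is the projection. Both $\iota$ and $\rho$ commute with all
$y_i$, and $\rho(v\cdot\iota m)=m$. So \ref{extract} applies.
\end{proof}

\section{A diagram without secondary lift}\label{diagram}

Next we construct a finite diagram which has no secondary lift. We start from a
cohomology class on which the secondary differential $\beta P^1$ (for $p=2$,
$\beta Sq^2$) is nonzero. The use of Steenrod operations to obstruct the
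realization of modules goes back to work on Steenrod's problem \cite{Ca,BH}.

Let $Q$ be the $(q+2)$-fold unreduced suspension of $S^1\cup_pe^2$, so that
$Q\simeq S^{q+3}\cup_pe^{q+4}$. The stable class $\alpha$ comes from an element of
order $p$ in $\pi_{q+3}S^4$. Extend this element to a cellular map $f:Q\to S^4$ and
let $K$ be the mapping cone. Thus
$$
K\simeq S^4\cup e^{q+4}\cup e^{q+5}.
$$
Let $\zeta$ generate $H^4(K;\kk)$. It is a map $\kk\to\Sigma^4\kk$ of constant
$K$-diagrams, and we denote its fiber by $C_\zeta$.

\begin{Lemma}\label{nolift}
The $K$-diagram $C_\zeta$ has no secondary lift.
\end{Lemma}

\begin{proof}
Suppose that $\tilde C$ is a secondary lift, and let $F$ be its value at the base
point. The reduction of $F$ is $\kk\oplus\Sigma^3\kk$. Choose $e_0\in\pi_0F$
reducing to a generator of the first summand. The restriction of $\tilde C$ to
$S^4$ is given by a clutching element $\gamma\in\pi_3\End(F)$. Its reduction is the
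clutching element of $C_\zeta$, which sends a generator of degree $0$ to a generator
of degree $3$. Hence $F$ is free on $e_0$ and $e_3=\gamma e_0$. In particular its
homotopy lies in the degrees $0$, $3$, $q$, $q+3$.

The obstructions to extending $e_3$ over the cells of $K$ lie in $\pi_6F$,
$\pi_{q+6}F$ and $\pi_{q+7}F$. These groups vanish, since $q$ is even and $q\ne6$.
So $e_3$ extends to a map $\Sigma^3\kt\to\tilde C$ from the constant diagram. The
cofiber of this map has value $\kt$ at the base point, with generator $e_0$. The
obstructions to extending this generator lie in $\pi_3\kt$, $\pi_{q+3}\kt$ and
$\pi_{q+4}\kt$, which vanish as well. So the cofiber is constant, and $\tilde C$ is
the fiber of a class in $\kt^4(K)$ which reduces to a unit multiple of $\zeta$.

It follows that the composite
$$
\Sigma^{q-1}\Sph/p\xrightarrow{\ f\ }\Sph_{(p)}\to C\alpha\to\kt
$$
is zero. On the other hand $f$ extends $\alpha$. Comparing the cofiber sequences of
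$\alpha$ and of the inclusion $S^{q-1}\to\Sigma^{q-1}\Sph/p$, we see that the
composite to $C\alpha$ is the projection to $S^q$ followed by a class of degree
$\pm p$ on the top cell, that is, by $\pm v$. So the displayed composite is the class
of $\pm v$ in $[\Sigma^{q-1}\Sph/p,\kt]=\pi_q\kt/p$. This class is nonzero, a
contradiction.
\end{proof}

From now on we put
$$
n=q+15=2p+13 .
$$

\begin{Lemma}\label{poset}
There is a finite subset $P\subset\Z^{n-3}$, with the induced order, such that $K$
is a homotopy retract of the nerve $|P|$.
\end{Lemma}

\begin{proof}
If $A\subset\RR^a$ is compact and $g:A\to S^b$ is continuous, then
$(z,t)\mapsto(t(1-t)z,\,t\,g(z))$ induces an embedding of the mapping cone of $g$ in
$\RR^a\times\RR^{b+1}$. The unreduced suspension of $A$ embeds in $\RR^{a+1}$. So
$S^1\cup_pe^2$ embeds in $\RR^4$, the space $Q$ embeds in $\RR^{q+6}$, and $K$ embeds
in $\RR^{q+11}$. We identify the last space with the hyperplane
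$H\subset\RR^{n-3}$ on which the sum of the coordinates vanishes. Being a finite
CW-complex, $K$ is a retract of an open neighborhood $W\subset H$.

For $a\in\RR^{n-3}$ with $\sum a_i\ge0$, the set $\Delta(a)=\{z\in H\mid z\le a\}$ is
a simplex or a point. One has $\Delta(a)\subset\Delta(b)$ if and only if $a\le b$.
The intersection $\Delta(a)\cap\Delta(b)$ is either empty or equal to
$\Delta(\min(a,b))$.

Cover $K$ by finitely many simplices $\Delta(a)$ contained in $W$, and let $Z$ be
their union. Then $K$ is a retract of $Z$. Let $P$ be the poset of nonempty
intersections of these simplices. By the nerve lemma $|P|\simeq Z$. Moreover $P$ is
isomorphic to a finite subposet of $\RR^{n-3}$, hence to one of $\Z^{n-3}$.
\end{proof}

\begin{Theorem}\label{bad}
There is a finite diagram $M$ on $\Z^n$ which has no secondary lift.
\end{Theorem}

\begin{proof}
Let $g:|P|\to K$ be a homotopy retraction as in \ref{poset}, and regard
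$C=g^*C_\zeta$ as a $P$-diagram. All its structure maps are equivalences. The same
would hold for a secondary lift, which would therefore be a diagram on $|P|$.
Restricting it to $K$ would contradict \ref{nolift}. So $C$ has no secondary lift.

Let $F_\bullet\to\kk$ be a resolution of the constant $P$-diagram by finitely
generated projective diagrams of $\kk$-modules. Represent
$g^*\zeta\in H^4(|P|;\kk)=\Ext^4_P(\kk,\kk)$ by a cocycle $F_4\to\kk$, and let $E$ be
the pushout of $F_3\leftarrow F_4\to\kk$. Then $C$ is represented by the complex
$$
E\to F_2\to F_1\to F_0 .
$$
The diagram $E$ is an extension of a subdiagram of $F_2$ by $\kk$. So all terms of
this complex take finitely generated free values.

Put $J=P\times\{0,1\}^3\subset\Z^n$. Define a $J$-diagram $L$ by placing $E$, $F_2$,
$F_1$, $F_0$ at the vertices $(0,0,0)$, $(1,0,0)$, $(1,1,0)$, $(1,1,1)$ of the cube,
with the differentials as structure maps, and placing zero at the other vertices.
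The total cofiber in the three directions of the cube is $C$. Total cofibers commute
with reduction, so $L$ has no secondary lift. By \ref{kappa}\,b),
$$
0\ne\kappa_L\in\Ext^{q+2}_J(L,L).
$$
This group is a finitely generated $\kk$-module. Hence $\kappa_L$ is not divisible by
$p^N$ for some $N$. Let $\pi:L\to L/p^N$ be the projection. The exact sequence
$0\to L\xrightarrow{p^N}L\to L/p^N\to0$ and the naturality of $\kappa$ give
$$
\kappa_{L/p^N}\circ\pi=\Sigma^{q+2}\pi\circ\kappa_L\ne0 .
$$
So $L/p^N$ has no secondary lift, by \ref{kappa}\,a).

Finally choose an upper bound $b\in\Z^n$ of $J$. For $a\le b$ let $M(a)$ be the
ordinary colimit of $L/p^N$ over $\{j\in J\mid j\le a\}$, and put $M(a)=0$
otherwise. This is a finite diagram whose restriction to $J$ is $L/p^N$. Hence it
has no secondary lift.
\end{proof}

\section{Actions on Kirchberg algebras}

Before the main theorem we give an application in which $J$ is the classifying space
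of a finite group. The lifting problem asks whether every action of a finite group on
the $K$-groups of a Kirchberg algebra in the UCT class is induced by an action on the
algebra. It was first studied by Benson, Kumjian and Phillips \cite{BKP}. The answer
is positive for groups of prime order by Spielberg \cite{Sp}, and for groups with
cyclic Sylow subgroups by Katsura \cite{Ka}. The example below is a $K$-theoretic
analogue of Carlsson's counterexample to Steenrod's problem \cite{Ca}.

In this section $p=q=2$ and $V=(\Z/2)^3$. Write $H^*(V;\F_2)=\F_2[a,b,c]$, and let
$\xi\in H^4(V;\Z)$ be the integral Bockstein of $abc+a^3$. Its reduction modulo $2$ is
$$
\bar\xi=abc(a+b+c)+a^4 .
$$
Let $F_\bullet\to\Z$ be the standard free $\Z V$-resolution, of ranks $1,3,6,\dots$.
Let $E$ be the pushout of $F_3\leftarrow F_4\to\Z$, where the second map is a cocycle
representing $\xi$. Then $E$ is an extension of the third syzygy of $\Z$ by $\Z$. As
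an abelian group it is $\Z^{32}$.

\begin{Theorem}\label{kirchberg}
There is no action of $V$ on a $C^*$-algebra $A$ such that $K_1(A)=0$ and
$K_0(A)\cong E$ as a $V$-module.
\end{Theorem}

There is a unital Kirchberg algebra in the UCT class with $K_0=\Z^{32}$, $K_1=0$ and
$[1]=0$, see \cite{Ro}. So the lifting problem has a negative answer for $(\Z/2)^3$.

\begin{proof}
We localize at $2$. Topological $K$-theory is a functor from $C^*$-algebras to
$KU$-modules, see for example \cite{LN}, and the image of $v$ in $\pi_*KU_{(2)}$ is
invertible. So by \ref{extract} such an action would give a secondary lift of the
$BV$-diagram $E$.

Put $D_3=E$, and for $i=2,1,0$ let $D_i$ be the cofiber of the map $D_{i+1}\to F_i$
induced by the differential. Then $D_0$ is the complex $E\to F_2\to F_1\to F_0$, which
is the fiber of $\xi:\kk\to\Sigma^4\kk$. We claim that all $D_i$ have secondary lifts.
Suppose that $\tilde D_{i+1}$ is given. The homology of $D_{i+1}$ is $\kk$-free and
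lies in degrees $0$ and $2-i$. Since $\pi_1\kt=0$, the underlying $\kt$-module of
$\tilde D_{i+1}$ is a sum of shifted free modules. Now $F_i$ is coinduced from the
trivial group. So the map $D_{i+1}\to F_i$ corresponds to a nonequivariant map to a
free $\kk$-module, and therefore it lifts. The cofiber of the lifted map is a
secondary lift of $D_i$.

The underlying module of $\tilde D_0$ is the cone of $\lambda v:\Sigma^2\kt\to\kt$ for
some $\lambda\in\kk$. If $\lambda$ were a unit, then $\tau_{\le3}\tilde D_0$ would be
$\kk$. The map $\tau_{\le3}\tilde D_0\to D_0$ would then be a section of $D_0\to\kk$,
contrary to $\xi\ne0$. So $\lambda$ is even.

Let $\kb$ be the square-zero extension of $\kk$ by $\Sigma^2\F_2$ obtained from $\kt$
by reducing $\pi_2$ modulo $2$. Since $\kt\simeq\tau_{\le2}ku_{(2)}$, the $k$-invariant
of $\kb$ is $Sq^3$. The underlying module of $\kb\ox_{\kt}\tilde D_0$ is
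$\kb\oplus\Sigma^3\kb$, with homotopy in degrees $0,2$ and $3,5$. Postnikov truncation
thus exhibits this diagram as the fiber of a map $L_0\to\Sigma^4L_1$ which reduces to
$\xi$. Here $L_0$ and $L_1$ are diagrams of free $\kb$-modules of rank one with
constant reduction. They are classified by classes $c_0,c_1\in H^3(V;\F_2)$.

Over any base space, the obstruction to lifting a class $\xi\in H^4(-;\kk)$ to a map
$L_0\to\Sigma^4L_1$ is a class in $H^7(-;\F_2)$ which depends naturally on
$(c_0,c_1,\xi)$. It vanishes for $\xi=0$ and equals $Sq^3\bar\xi$ for $c_0=c_1=0$. By
the K\"unneth formula for $K(\F_2,3)^2\times K(\kk,4)$, it is congruent to
$Sq^3\bar\xi$ modulo $\bar\xi$. In our case it vanishes, so $\bar\xi$ divides
$Sq^3\bar\xi$.

Since $Sq^1\bar\xi=0$, we have $Sq^3\bar\xi=Q_1\bar\xi$, where the Milnor derivation
$Q_1$ sends a linear form to its fourth power. Thus
$$
Sq^3\bar\xi=abc(a+b+c)\bigl(a^3+b^3+c^3+(a+b+c)^3\bigr)
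=abc(a+b+c)(a+b)(b+c)(c+a).
$$
Hence $\bar\xi$ is a product of four distinct linear forms. But $\bar\xi\equiv a^4$
modulo $b$, and only two linear forms are congruent to $a$ modulo $b$. This is a
contradiction.
\end{proof}

\section{The derived category of complex cobordism}

We now compare sections \ref{alg} and \ref{lifts} on the diagram constructed in
section \ref{diagram}. Recall that $n=2p+13$.

\begin{Theorem}\label{main}
Let $R$ be $MU$, or $MU_{(p)}$, or a ring spectrum with an admissible sequence of
length $2p+13$ in the sense of \ref{admissible}. Let $\T$ be the homotopy category of
an idempotent complete stable $\infty$-category which contains an object with
endomorphism ring spectrum $R$. Then $\T$ is not weakly algebraic. In particular,
neither the derived category of $R$ nor its subcategory of compact objects is an
algebraic triangulated category.
\end{Theorem}

\begin{Examples}\label{examples}
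The following ring spectra have admissible sequences of length $n$.

\noindent1. The spectrum $BP$, at every prime. Quillen's projection is a map of ring
spectra $MU\to BP$ by \cite{CM}. Take $R_0=MU$, and let $x_i$ be a unit multiple of
$v_{i+1}$ which comes from $\pi_*MU$.

\noindent2. The spectra $BP\langle h\rangle$ for $h\ge2p+14$ and $E(h)$ for
$h\ge2p+15$, with any associative $MU$-algebra structure \cite{An}. Take the same
$x_i$. In both cases the condition on $h$ says that the coefficient ring has global
dimension at least $2p+15$.

\noindent3. The Lubin--Tate spectra $E_h$ at the prime $2$ for $h\ge19$. Take
$R_0=E_h$ and $x_i=u_{i+1}$.

\noindent4. The group ring $KU[\Z^m]$ for $m\ge17$. Take $p=2$ and $x_i=z_i-1$, where
the $z_i$ form a basis of $\Z^m$. By \cite{BEL} the equivariant Kasparov category
$KK^{\Z^m}$ is the homotopy category of an idempotent complete stable
$\infty$-category, in which induction from the trivial group is left adjoint to
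restriction. So $C_0(\Z^m)$ has endomorphism ring spectrum $KU[\Z^m]$, and
$KK^{\Z^m}$ is not algebraic for $m\ge17$.
\end{Examples}

\begin{Remark}
We do not claim that the number $2p+13$ is minimal. For $BP\langle h\rangle$ and
$E(h)$ the theorem says nothing about the seventeen global dimensions from $2p-2$ to
$2p+14$. It also does not cover Lubin--Tate spectra at odd primes, since their
homotopy is not concentrated in degrees divisible by $q$.
\end{Remark}

\begin{proof}[Proof of \ref{main}]
Suppose that $\T$ is weakly algebraic, and let $M$ be the finite diagram of
\ref{bad}. The category $\T$ is idempotent complete.

First let $x$ be an admissible sequence of length $n$ for $R$. By \ref{algebraic} and
\ref{spectral} there are $e\ge0$ and an $R$-module $X$ with $\pi_*X\cong M^{(e)}$. By
\ref{topological} the diagram $M$ has a secondary lift. This contradicts \ref{bad}.

Now let $R$ be $MU$ or $MU_{(p)}$. For $1\le i\le n$ let $x_i\in\pi_*R$ be a polynomial
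generator of degree $2(p^{i+1}-1)$. These elements form a parameter sequence. Their
images in $\pi_*BP$ are polynomial generators of degree greater than $q$, so they form
an admissible sequence for $BP$. As before there are $e\ge0$ and an $R$-module $X$ with
$\pi_*X\cong\pi_*R\ox_{\Z[y]}M$, where $y_i\mapsto x_i^{p^e}$. Applying \ref{flat}\,a)
to $\pi_*R$ gives
$$
\Tor^{\pi_*R}(\pi_*BP,\pi_*X)=\Tor^{\Z[y]}(\pi_*BP,M),
$$
and by \ref{flat}\,a) for $\pi_*BP$ the right side is concentrated in homological
degree $0$. So the $BP$-module $BP\ox_RX$ has homotopy $\pi_*BP\ox_{\Z[y]}M$. By
\ref{topological} the diagram $M$ has a secondary lift, which again contradicts
\ref{bad}.
\end{proof}

\end{document}
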